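\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}

\begin{document}

\title[A transcendental Grauert--Riemenschneider criterion]{On the Grauert--Riemenschneider criterion for transcendental classes on a compact complex manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a closed positive $(1,1)$-current with $\int_XT_{ac}^n>0$ on a compact complex $n$-fold $X$. We prove that the class of $T$ contains a K\"ahler current if $n\le4$, and in every dimension if $T$ has bounded potentials. No special Hermitian metric and no bound on Monge--Amp\`ere masses is assumed. This proves Boucksom's conjecture up to dimension four, the Demailly--P\u aun conjecture in dimension three, and the semipositive case of both in all dimensions.
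\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a compact connected complex manifold of dimension $n$. The Grauert--Riemenschneider conjecture, proved by Siu \cite{Siu84} and again by Demailly \cite{Dem85}, says that a line bundle on $X$ is big if it has a curvature form which is semipositive, and positive at one point. We study the same question for transcendental classes.

A Bott--Chern class $\alpha\in H^{1,1}_{BC}(X,\mathbb R)$ is \emph{big} if it contains a K\"ahler current. Following Boucksom \cite{Bou02}, put
\[
\vol(\alpha)=\sup_T\int_XT_{ac}^n .
\]
Here $T$ runs over the positive currents in $\alpha$, and $T_{ac}$ is the absolutely continuous part. The volume is $0$ if there is no such $T$. Boucksom proved that on a K\"ahler manifold $\alpha$ is big if and only if $\vol(\alpha)>0$. Without the K\"ahler hypothesis there are two conjectures.

\begin{conj}[\cite{Bou02}]\label{conjB}
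If $\vol(\alpha)>0$, then $X$ is in the Fujiki class, and hence $\alpha$ is big.
\end{conj}

\begin{conj}[\cite{DP04}]\label{conjDP}
If $\alpha$ is nef and $\alpha^n>0$, then $\alpha$ is big.
\end{conj}

Both are known for surfaces. For transcendental classes in dimension $n\ge3$, the earlier results known to us all put a hypothesis on $X$. Assuming a Hermitian metric with $\partial\bar\partial\omega^k=0$ for all $k$, Chiose \cite{Chi16} proved Conjecture \ref{conjDP} and Wang \cite{Wan17} proved Conjecture \ref{conjB}. Assuming a pluriclosed metric, Conjecture \ref{conjDP} was proved for $n=3$ by Chiose, for semipositive forms by Nguyen \cite{Ngu16}, and for bounded potentials by Li--Wang--Zhou \cite{LWZ}. Guedj--Lu \cite{GL22} and Boucksom--Guedj--Lu \cite{BGL} proved the two conjectures when $X$ has the \emph{bounded mass property}, that is, when $\int_X(\omega+dd^c\varphi)^n$ is bounded over smooth $\omega$-psh functions $\varphi$. However, Xia--Zhang \cite{XZ26} showed that this property fails on a Hopf threefold. The recent work on transcendental Morse inequalities \cite{Tos26,LMMQ} concerns manifolds already in the Fujiki class.

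Our main result has no hypothesis of this kind.

\begin{thm}\label{main}
Let $T$ be a closed positive $(1,1)$-current on a compact connected complex $n$-fold $X$, with $\int_XT^n_{ac}>0$. Suppose that
\begin{itemize}
\item[(a)] $n\le4$, or
\item[(b)] $T$ has bounded potentials or analytic singularities.
\end{itemize}
Then $X$ is in the Fujiki class and $\{T\}$ is big.
\end{thm}

\begin{cor}\label{cor}
In every dimension, a smooth closed semipositive $(1,1)$-form which is positive at one point has a big class. Moreover, Conjecture \ref{conjDP} holds for $n=3$.
\end{cor}

The proof has two parts. For a smooth real $(1,1)$-form $\theta$ and a class $\alpha$, set
\[
I(\theta)=\int_{\{\theta>0\}}\theta^n,\qquad h(\alpha)=\inf_{\theta\in\alpha}I(\theta).
\]
The invariant $h$ is due to Demailly \cite{Dem10}. We write $\alpha_1\boxplus\alpha_2=pr_1^*\alpha_1+pr_2^*\alpha_2$, and likewise for forms and functions. The first part is a criterion valid in all dimensions.

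\begin{thm}\label{criterion}
Suppose that $X$ satisfies the condition
\begin{equation}\tag{$\dagger$}
h(\alpha_1\boxplus\alpha_2)>0\ \text{ on }X\times X\text{ for some }\alpha_1,\alpha_2\in H^{1,1}_{BC}(X,\mathbb R).
\end{equation}
Then $X$ is in the Fujiki class.
\end{thm}

The second part verifies $(\dagger)$. Write $T=\theta+dd^c\phi$ with $\phi\le0$, choose a Hermitian metric $\omega\ge2\theta$, and put
\[
\cM(t)=\sup\Big\{\int_X(2\omega+dd^c\varphi)^{n-2}\wedge\omega^2:\ \varphi\ \omega\text{-psh},\ \max(\phi,-t)\le\varphi\le0\Big\}.
\]

\begin{thm}\label{growth}
If $T\ge0$ and $\liminf_{t\to\infty}\cM(t)/t=0$, then
\[
h(\{T\}\boxplus\{T\})\ge\binom{2n}{n}\Big(\int_XT_{ac}^n\Big)^2 .
\]
\end{thm}

The bounded mass property makes $\cM$ bounded, so these two theorems also contain the criterion of \cite{BGL}. We do not prove Conjecture \ref{conjB} for arbitrary singularities when $n\ge5$, nor Conjecture \ref{conjDP} for arbitrary nef classes when $n\ge4$; see Remark \ref{open}.

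Here is the idea of Theorem \ref{criterion}. By induction on the dimension, all proper subvarieties are in the Fujiki class. This bounds the Monge--Amp\`ere mass of potentials with controlled poles by a polynomial in their depth $L$. Chiose's Cauchy--Schwarz argument then gives a current whose means over small ellipsoids have positivity at least $cL^{-\nu}$. The diagonal of $X\times X$, which also plays a role in \cite{DP04}, provides a singular metric on $T_X$. With it we choose an ellipsoid at each point by the minimum principle, in a variant of the Kiselman--Demailly regularization \cite{Kis78,Dem92}. The loss of positivity is then a closed form, up to an error $O(e^{-cL})$. For large $L$ we obtain a K\"ahler current.

Section \ref{prelim} collects the tools we quote. Section \ref{morse} studies $h$, Section \ref{tangent} constructs the metric on $T_X$, and Section \ref{average} proves positivity on average. Theorem \ref{criterion} is proved in Section \ref{kahler}, and the remaining statements in Section \ref{GR}.

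\section{Technical preliminaries}\label{prelim}

Curves are K\"ahler, so we assume $n\ge2$. We use $dd^c=\frac i\pi\partial\bar\partial$, and write $\eta_\varphi=\eta+dd^c\varphi$ for a smooth real $(1,1)$-form $\eta$, closed or not. The letters $c,C$ denote positive constants. A \emph{tower} is a finite composition of blow-ups with smooth centers.

\subsection{Products of currents}
Bedford--Taylor products of bounded quasi-psh functions are local in the plurifine topology (see \cite[\S2]{BGL}). They are therefore defined, for arbitrary quasi-psh potentials, on the set where these are finite. A product of positive currents dominates the pointwise product of their absolutely continuous parts. We also use Skoda's estimate: for given $\eta$,
\begin{equation}\label{skoda}
\int_Xe^{-c\varphi}\omega^n\le C\quad\text{for all $\eta$-psh $\varphi$ with }\sup\varphi=0 .
\end{equation}
The next two lemmas are standard in Hermitian pluripotential theory; compare \cite{KN15,GL22}.

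\begin{lem}\label{compare}
Let $a,b$ be $\eta$-psh with $b\le a+R$, and let $a$ be bounded below on $W=\{a<b\}$. If $\sigma$ is a product of $n-k$ smooth semipositive $(1,1)$-forms, then
\[
\int_W\sigma\wedge\eta_b^k\le\int_W\sigma\wedge\eta_a^k+R\int_W\Big|dd^c\Big(\sigma\wedge\sum_{j=0}^{k-1}\eta_a^j\wedge\eta_b^{k-1-j}\Big)\Big|.
\]
The last term is expanded by the Leibniz rule, with $d\eta_a=d\eta_b=d\eta$.
\end{lem}

\begin{proof}
Put $a'=\max(a,\inf_Wa-1)$ and $b'=\max(a',b-\delta)$, where $\delta>0$. These functions are bounded, and Stokes' formula gives
\[
\int_X\sigma\wedge(\eta_{b'}^k-\eta_{a'}^k)=\int_X(b'-a')\,dd^c\Big(\sigma\wedge\sum_j\eta_{a'}^j\wedge\eta_{b'}^{k-1-j}\Big).
\]
The two measures on the left agree outside $\{b-\delta\ge a'\}\subset W$, and both are positive on $W$. Use plurifine locality and let $\delta\to0$.
\end{proof}

\begin{lem}\label{envelope}
Let $f$ be smooth, and let $u\not\equiv-\infty$ be the largest $\eta$-psh function below $f$. Then $\int_{\{u>-\infty\}}\eta_u^n\le I(\eta_f)$.
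\end{lem}

\begin{proof}
By balayage on small balls, $\eta_u^n$ vanishes on the open set $\{u<f\}$. On $\{u=f\}$ we have $\eta_f\ge0$, so $f$ is $(\eta+\delta\omega)$-psh near this set. The maximum principle gives $\eta_u^n\le(\eta_f+\delta\omega)^n$ on $\{u=f\}$. Let $\delta\to0$.
\end{proof}

\subsection{The Fujiki class}
The Fujiki class is stable under surjective holomorphic images and bimeromorphic maps. A manifold in this class becomes K\"ahler after a tower, by \cite{Var89} and Hironaka's theorems. A compact manifold carrying a K\"ahler current is in the Fujiki class \cite[Theorem 0.7]{DP04}.

\subsection{The minimum principle}
The following is Loeb's extension of Kiselman's theorem.

\begin{thm}[\cite{Kis78,Loe85}]\label{loeb}
Let $U\subset\mathbb C^n$ be a ball. Let $\cA'\subset GL_n(\mathbb C)$ be a connected pseudoconvex open set, invariant under right multiplication by $U(n)$. If $F$ is psh and $U(n)$-invariant on $U\times\cA'$, then $\inf_{A\in\cA'}F(\cdot,A)$ is psh or identically $-\infty$.
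\end{thm}

\subsection{Direct images and multiplier ideals}
Let $\cI(\psi)$ be the ideal of germs $f$ with $|f|^2e^{-2\psi}$ locally integrable. A singular Hermitian metric on a vector bundle is measurable, and finite and positive definite almost everywhere. It is \emph{negatively curved} if $\log|e|$ is psh for every local holomorphic section $e$. Locally, such a metric is a decreasing limit of smooth Griffiths seminegative ones. So the property passes to tensor products and exterior powers, and $\log|\cdot|$ is psh on the total space \cite{PT18}.

\begin{thm}[{\cite{PT18}, \cite[Theorem 21.1]{HPS18}}]\label{hps}
Let $\varpi:E\to B$ be a projective surjective morphism of connected complex manifolds. Let $\psi$ be a psh weight on a line bundle $H\to E$. Then the dual of the fiberwise $L^2$ metric on $\varpi_*(K_{E/B}\otimes H\otimes\cI(\psi))$ is negatively curved on the locally free locus.
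\end{thm}

\begin{thm}[{\cite[Proposition 3.6]{DX24}}]\label{dx}
On a compact K\"ahler manifold, let $\theta$ be closed and let $\psi$ be $\theta$-psh with positive non-pluripolar mass. Then there is $\psi'\le\psi$ such that $\theta_{\psi'}$ is a K\"ahler current.
\end{thm}

\section{The Morse integral of a class}\label{morse}

Our first lemma uses Lamari's separation argument \cite{Lam99}. Closely related statements are \cite[Proposition 2.3]{Tos26} and \cite[Proposition 5.3]{LMMQ}.

\begin{lem}\label{distribute}
Suppose $h(\alpha)>0$, and let $\mu$ be a probability measure with continuous density. Then $\alpha$ contains a positive current $T$ with $T^n_{ac}\ge h(\alpha)\mu$.
\end{lem}

\begin{proof}
Write $h=h(\alpha)$ and fix $\theta\in\alpha$. Let $\mathcal C$ be the set of positive $(1,1)$-currents $S$, not necessarily closed, with $S_{ac}^n\ge h\mu$. It is convex and weakly closed. Indeed, by the arithmetic--geometric mean inequality and Lebesgue differentiation, it is defined by the inequalities
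\[
S\wedge g^{n-1}\ge(h\mu)^{1/n}(g^n)^{1-1/n}
\]
between measures, where $g$ runs over Hermitian metrics. Pairing with a Gauduchon metric bounds the mass of $S$ in terms of $S+dd^cu$. Hence $\mathcal C+dd^c\mathcal D'$ is closed too.

Suppose $\theta$ is not in this set. By Hahn--Banach there is a smooth $dd^c$-closed $(n-1,n-1)$-form $G$ with $\int\theta\wedge G<\inf_{S\in\mathcal C}\int S\wedge G$. Necessarily $G\ge0$. After a small perturbation we may assume $G=g^{n-1}$ with $g$ Gauduchon.

Solve $\theta_f\wedge g^{n-1}=\lambda g^n$ with $\lambda$ constant. Where $\theta_f>0$ we have $\theta_f^n\le\lambda^ng^n$. Thus $\lambda>0$ and $h\le\lambda^n\int g^n$. The form $S=(h\mu/g^n)^{1/n}g$ belongs to $\mathcal C$, and H\"older's inequality gives
\[
\int S\wedge G\le h^{1/n}\Big(\int g^n\Big)^{1-1/n}\le\lambda\int g^n=\int\theta\wedge G .
\]
This is a contradiction.
\end{proof}

Let $D$ be a smooth connected hypersurface, with canonical section $s$. Choose a metric on $\cO(D)$ with $|s|\le1$ and curvature $\Theta$, so that $dd^c\log|s|=-\Theta$ off $D$. The next lemma is a counterpart for smooth forms of the formula expressing a volume as an integral of restricted volumes (cf. \cite{WN}).

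\begin{lem}\label{shell}
Let $\theta$ be closed. Let $f_\lambda$, $0\le\lambda\le b$, be a smooth family of smooth functions on $X$, independent of $\lambda$ near $0$ and near $b$. Put $\theta^\lambda=\theta-\lambda\Theta+dd^cf_\lambda$. There are smooth functions $u_R$, equal to $f_0$ near $D$, such that
\[
\limsup_{R\to\infty}I(\theta+dd^cu_R)\le I(\theta^b)+n\int_0^bI(\theta^\lambda|_D)\,d\lambda .
\]
\end{lem}

\begin{proof}
Take a smooth convex function $\xi$ with $\xi=0$ on $(-\infty,0]$, $\xi''>0$ on $(0,1)$ and $\xi'=b$ on $[1,\infty)$. Its Legendre transform $\xi^*$ is uniformly convex on $[0,b]$. For large $K$, the expression maximized in
\[
U(x,\tau)=\max_{0\le\lambda\le b}\{f_\lambda(x)+\lambda\tau-K\xi^*(\lambda)\}
\]
is therefore uniformly concave in $\lambda$. The maximizer is $\lambda=U_\tau$. It equals $0$ for $\tau\le0$ and $b$ for $\tau\ge K$. The function $U$ is smooth. For interior $\lambda$ this follows from the implicit function theorem. For $\lambda$ near an endpoint, $U=f_\lambda+K\xi(\tau/K)$.

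Set $u_R=U(x,\log|s|+R)$. Off $D$,
\[
\theta+dd^cu_R=\theta^\lambda+U_{\tau\tau}\tfrac i\pi\beta\wedge\bar\beta,\qquad \beta=\partial\log|s|+\partial\dot f_\lambda ,
\]
where the dot is $\partial/\partial\lambda$ and $\lambda$ is the maximizer. Outside the shell $\{0\le\log|s|+R\le K\}$, this form equals $\theta^b$, except on a shrinking neighborhood of $D$ where it equals $\theta^0$. On the shell its $n$-th power is
\[
(\theta^\lambda)^n+nU_{\tau\tau}\tfrac i\pi\beta\wedge\bar\beta\wedge(\theta^\lambda)^{n-1},
\]
and it can be positive only where $\theta^\lambda>0$ on $\ker\beta$.

In coordinates with $D=\{z_1=0\}$ we have $\beta=dz_1/2z_1+O(1)$. So $\ker\beta$ tends to $T_D$, and the leading term of $\frac i\pi\beta\wedge\bar\beta$ is $d\tau\wedge d\arg z_1/2\pi$. Integrating with $d\lambda=U_{\tau\tau}d\tau$ gives the claim.
\end{proof}

\begin{prop}\label{restrict}
\begin{itemize}
\item[(i)] If $\pi:X'\to X$ is a tower, then $h(\pi^*\alpha)\ge h(\alpha)$.
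\item[(ii)] If $h(\alpha)>0$, then $h\big((\alpha-\lambda\{D\})|_D\big)>0$ for some $\lambda\ge0$.
\end{itemize}
\end{prop}

\begin{proof}
(i) It suffices to treat one blow-up, with exceptional divisor $D$. Let $\theta\in\alpha$ and $f\in C^\infty(X')$. Apply Lemma \ref{shell} to $\pi^*\theta$ and to a family of multiples of $f$ going from $f_0=0$ to $f_b=f$. The functions $u_R$ vanish near $D$, so they descend to $X$. Thus $h(\alpha)\le I(\pi^*\theta-b\Theta+dd^cf)+O(b)$. Let $b\to0$.

(ii) Choose $b$ so large that $\alpha-b\{D\}$ has negative degree for a Gauduchon metric. This class has a representative $\theta^b$ of negative trace, so $I(\theta^b)=0$. Suppose that all the restricted classes have $h=0$, and let $\varepsilon>0$. By compactness of $[0,b]$, there is a piecewise constant family $f_\lambda$ with $I(\theta^\lambda|_D)<\varepsilon$. Smooth its jumps, and join it to the chosen $\theta^b$, by convex interpolation over very short intervals. Lemma \ref{shell} gives $h(\alpha)\le2nb\varepsilon$, which is false for small $\varepsilon$.
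\end{proof}

\begin{cor}\label{inherit}
Condition $(\dagger)$ passes to towers over $X$ and to smooth connected hypersurfaces of $X$. It implies that $h(\alpha_j)>0$, and hence that $\alpha_j$ is pseudo-effective.
\end{cor}

\begin{proof}
Apply Proposition \ref{restrict} to one factor at a time. For the second assertion, note that $I(\theta_1\boxplus\theta_2)=\binom{2n}nI(\theta_1)I(\theta_2)$, and use Lemma \ref{distribute}.
\end{proof}

\section{A singular metric on the tangent bundle}\label{tangent}

\begin{prop}\label{metric}
Suppose that $X$ satisfies $(\dagger)$. Then there are a smooth closed form $\vartheta$ with pseudo-effective class, a quasi-psh function $w$, and a singular Hermitian metric $P$ on $T_X$, such that $\log|v|_P$ is $\vartheta$-psh on the total space and
\begin{equation}\label{Pbound}
e^w|v|_\omega\le|v|_P\le|v|_\omega\quad\text{almost everywhere.}
\end{equation}
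Given $m\ge1$, after replacing $X$ by a tower we may also assume that $\cO(-D)\subset\cI(mw)$ for an effective divisor $D$.
\end{prop}

\begin{proof}
Let $\mathcal S\subset H^{1,1}_{BC}(X,\mathbb R)$ be the linear span of the pseudo-effective cone. Call a torsion-free coherent sheaf \emph{admissible} if, outside an analytic set of codimension at least two, it has a singular Hermitian metric with the following property: for some closed $\vartheta$ with $\{\vartheta\}\in\mathcal S$, the function $\log|e|$ is $\vartheta$-psh for all local sections $e$.

Subsheaves, tensor products and exterior powers of admissible sheaves are admissible. So is a line bundle with $c_1\in\mathcal S$. If $\mathcal G$ is admissible of rank $r$, the metric on $\det\mathcal G$ shows that $r\{\vartheta\}-c_1(\mathcal G)$ is pseudo-effective. Thus $c_1(\mathcal G)\in\mathcal S$. It follows that $\mathcal G^*$ is admissible, since it equals $\Lambda^{r-1}\mathcal G\otimes(\det\mathcal G)^{-1}$ outside codimension two.

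We show that $T_X$ is admissible. Blow up the diagonal of $X\times X$. The exceptional divisor is the bundle $\varpi:E\to X$ of lines in $T_X$. By Proposition \ref{restrict} and Lemma \ref{distribute}, some class $\varpi^*(\alpha_1+\alpha_2)+\lambda c_1(\cO_E(1))$ contains a positive current $S$ with $S_{ac}>0$ almost everywhere. By Fubini's theorem, the restriction of $S$ to almost every fiber has the same property. In particular $\lambda>0$.

Thus $S/\lambda$ defines a weight $\psi$ on $\cO_E(1)$. This weight becomes psh on adding a local potential, pulled back from $X$, of a form in $(\alpha_1+\alpha_2)/\lambda\in\mathcal S$. Put
\begin{align*}
\mathcal E_k&=\varpi_*\big(K_{E/X}\otimes\cO_E(k)\otimes\cI(k\psi)\big),\\
\mathcal F_k&=\varpi_*\big(K_{E/X}\otimes\cO_E(k-1)\otimes\cI(k\psi)\big)\subset\mathcal E_{k-1}.
\end{align*}
Theorem \ref{hps}, applied locally on $X$, shows that $\mathcal E_k^*$ is admissible. Hence so are $\mathcal E_k$ and $\mathcal F_k$, when nonzero.

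We claim that $\mathcal F_k\ne0$ for some $k$. Choose a fiber $E_x\simeq\mathbb P^{n-1}$ as above, at which generic base change holds for all $k$. By Theorem \ref{dx}, $\psi|_{E_x}$ dominates a weight $\psi'$ with strictly positive curvature current. For large $k$, Nadel vanishing and Castelnuovo--Mumford regularity show that $K_{E_x}\otimes\cO(k-1)\otimes\cI(k\psi')$ is globally generated. The Ohsawa--Takegoshi theorem gives $\cI(k\psi')\subset\cI(k\psi)\cO_{E_x}$, and the claim follows.

Since $\varpi_*\cO_E(1)=\Omega_X^1$, multiplication of fiberwise polynomials gives an injection $\Omega^1_X\to\mathcal Hom(\mathcal F_k,\mathcal E_k)$. So $\Omega_X^1$ is admissible, and therefore $T_X$ is.

Write the resulting twisting class as $\beta_+-\beta_-$ with $\beta_\pm$ pseudo-effective. Multiplying the norm by the exponential of a potential for $\beta_-$ changes the twist to $\beta_+$. Psh functions extend across codimension two and are locally bounded above, so we may normalize $|v|_P\le|v|_\omega$. Let $w$ be the logarithm of the ratio of the norms induced by $P$ and $\omega$ on $\det T_X$. It is quasi-psh, and \eqref{Pbound} holds.

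Finally, let $\pi$ be a tower principalizing $\cI(mw)$. Pull $P$ back by $d\pi$ and renormalize it. Then \eqref{Pbound} holds with $w'=w\circ\pi+\log|\det d\pi|-C$. The ideal $\cI(mw')$ is trivial outside a divisor. By the Nullstellensatz it contains $\cO(-D)$ for a multiple $D$ of that divisor.
\end{proof}

\section{Positivity on average}\label{average}

For a nonzero coherent ideal $\cJ$, fix a continuous function $\rho_\cJ:X\to[-\infty,0]$ which is locally $\log\sum|f_j|+O(1)$, where the $f_j$ generate $\cJ$. For an analytic set $Z$ we write $\rho_Z=\rho_{\cI_Z}$.

\subsection{Masses near a subvariety}

\begin{lem}\label{tame}
Suppose that every proper irreducible subvariety of $X$ is in the Fujiki class. Given $\cJ$, $\omega$ and $B>0$, there are $C,\nu$ such that
\[
\int_{\{\varphi>B\rho_\cJ-L\}}(\omega+dd^c\varphi)^n_{ac}\le CL^\nu
\]
for all $L\ge1$ and all $\omega$-psh functions $\varphi\le0$.
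\end{lem}

\begin{proof}
Since $B$ and $\omega$ are arbitrary, the assertion depends only on the zero set $Z$ of $\cJ$.

First suppose that $Z=D$ is a smooth K\"ahler hypersurface. In this case we need no other hypothesis on $X$. Choose $\omega$ with $\omega|_D$ closed, and so large that $B\log|s|$ is $\omega$-psh. For small $\kappa>0$, in coordinates with $D=\{z_1=0\}$,
\[
\gamma:=2\omega+\kappa\,dd^c|s|\ge c\big(\omega+|z_1|^{-1}i\,dz_1\wedge d\bar z_1\big).
\]
The forms $d\omega$ and $dd^c\omega$ pull back to zero on $D$. So each of their monomials has a coefficient $O(|z_1|)$, or contains $dz_1$ or $d\bar z_1$. Hence $|d\omega|_\gamma+|dd^c\omega|_\gamma\le C|s|^{1/2}$.

Put $u=\max(\varphi,B\log|s|-L,-R)+\kappa|s|$ and $\Omega=3\omega+dd^cu\ge\gamma$. Stokes' formula gives
\begin{align*}
\int_X\Omega^n-\int_X(3\omega)^n&=\sum_{j=0}^{n-1}\int_Xu\,dd^c\big(\Omega^j\wedge(3\omega)^{n-1-j}\big)\\
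&\le C\int_X\big(L+|\log|s||\big)|s|^{1/2}\,\Omega^n .
\end{align*}
Let $r=(C'L)^{-4}$ with $C'$ large. The part of the last term over $\{|s|\le r\}$ is at most $\frac12\int\Omega^n$, and can be absorbed. Cover $\{|s|\ge r\}$ by $O(r^{-2n})$ balls of radius $cr$, on whose doubles $|u|\le CL$. The Chern--Levine--Nirenberg inequality bounds the mass of each ball by $CL^n$. Thus $\int\Omega^n\le CL^{9n+1}$, uniformly in $R$. Letting $R\to\infty$ proves this case.

For general $Z$ we use induction on $\dim Z$. The inclusion
\begin{equation}\label{union}
\{\varphi>B(\rho+\rho')-L\}\subset\{\varphi>2B\rho-L\}\cup\{\varphi>2B\rho'-L\}
\end{equation}
reduces us to irreducible $Z$. Blow up $X$ along smooth centers lying over a proper analytic subset $Z_1\subset Z$, until the strict transform of $Z$ is smooth and K\"ahler. Then blow up this strict transform. We obtain a tower $\pi$ with $\pi^{-1}Z=D\cup\pi^{-1}Z_1$, where $D$ is a smooth K\"ahler hypersurface. In particular
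\[
\pi^*\rho_Z\ge C(\rho_D+\pi^*\rho_{Z_1})-C .
\]
Apply \eqref{union}. The first set is handled upstairs by the case above, since $\pi^*\omega$ is dominated by a Hermitian metric. The second is handled on $X$ by induction.
\end{proof}

\subsection{Means over ellipsoids}
Fix finitely many coordinate charts $U_i$ and concentric balls $V_i\Subset V_i'\Subset U_i$, such that the $V_i$ cover $X$. In a chart, a frame of $T_X$ is a pair $(z,A)$ with $A\in GL_n(\mathbb C)$. Put
\[
\|A\|^2=\tfrac1n\operatorname{tr}A^*A,\qquad t=-\tfrac1n\log|\det A|,\qquad y=t+\log\|A\|\ge0 .
\]
Thus $e^{-t}$ measures the size of the ellipsoid $z+A\mathbb B$, where $\mathbb B$ is the unit ball, and $y$ measures its eccentricity. A change of chart changes $t$ and $y$ by $O(1)$. For a large fixed $t_0\ge1$, let
\[
\cA=\{A:\ t\ge t_0,\ y\le t/4n\}.
\]
On $\cA$ we have
\begin{equation}\label{small}
\|A\|\le e^{-t/2},\qquad\|A\|^2\|A^{-1}\|\le Ce^{-t+(n+1)y}\le Ce^{-t/2}.
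\end{equation}

Let $\chi$ be a smooth radial probability density supported in $\mathbb B$. For $(z,A)\in V_i'\times\cA$, write $\bar\varphi(z,A)=\int\varphi(z+A\zeta)\chi(\zeta)\,d\zeta$. If $\varphi$ is $\theta$-psh and $\theta=dd^cg$ on $U_i$, set
\[
M\varphi=\overline{\varphi+g}-g(z)=\bar\varphi+O(\|A\|).
\]
For $P,\vartheta$ as in Proposition \ref{metric}, with $\vartheta=dd^cg'$ on $U_i$, set
\[
p(z,A)=\int\big(\log\|A\|_{P(z+A\zeta)}+g'(z+A\zeta)\big)\chi(\zeta)\,d\zeta-g'(z),
\]
where $\|A\|_P^2=\frac1n\sum_j|Ae_j|_P^2$.

These functions are smooth and right $U(n)$-invariant. As functions of $(z,A)$, $M\varphi$ is $\theta$-psh and $p$ is $\vartheta$-psh. Let $\mathsf D$ denote the derivative along the dilations $A\mapsto e^\sigma A$. Radial means of psh functions increase with the radius, so
\begin{equation}\label{mono}
\mathsf DM\varphi\ge0,\qquad\mathsf Dp\ge1 .
\end{equation}

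\begin{lem}\label{means}
\begin{itemize}
\item[(i)] For $\theta$-psh $\varphi$ with $\sup\varphi=0$, we have $-Ct\le M\varphi\le C$, with $C$ independent of $\varphi$.
\item[(ii)] If $\varphi$ is quasi-psh and $\cJ\subset\cI(m\varphi)$, then $\bar\varphi\ge\frac1m(\rho_\cJ(z)-nt)-C$.
\item[(iii)] Suppose that a frame lies in $V_i'\times\cA$ and in $V_j'\times\cA$. Then the values of $M\varphi$ in the two charts differ by at most $Cte^{-t/2}$, uniformly for $\varphi$ as in \textup{(i)}. The same holds for $p$.
\end{itemize}
\end{lem}

\begin{proof}
The averaging measure has density at most $Ce^{2nt}$. So (i) follows from \eqref{skoda} and Jensen's inequality. For $f\in\cI(m\varphi)$, Jensen's inequality applied to $|f|^2e^{-2m\varphi}$, together with the sub-mean inequality for $\log|f|$, gives $\log|f(z)|-m\bar\varphi\le nt+C$. This is (ii).

For (iii), read the ellipsoid of chart $j$ in chart $i$. It is parametrized by $\zeta\mapsto z+AG(\zeta)$, with $G$ holomorphic on $3\mathbb B$. By \eqref{small}, $G=\mathrm{id}+O(e^{-t/2})$. Thus the density of $G_*(\chi\,d\zeta)$ differs from $\chi$ by $O(e^{-t/2})$, and it is supported in $2\mathbb B$. As in (i), $\int_{2\mathbb B}|\varphi(z+A\zeta)|\,d\zeta\le Ct$. This proves the claim for $M\varphi$.

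For $p$, the frame $A$ is also replaced by $AG'(\zeta)$. Since $\|AG'\|_P=(1+O(e^{-t/2}))\|A\|_P$ and $|\log\|A\|_P|\le|w|+Ct$, the same argument applies.
\end{proof}

The Cauchy--Schwarz step in the next proof is Chiose's \cite{Chi16}; see also \cite{Pop16}.

\begin{prop}\label{positive}
Suppose that every proper irreducible subvariety of $X$ is in the Fujiki class, and that $h(\{\theta\})>0$. Given $\cJ$ and $a\ge1$, there are $c,\nu>0$ with the following property. For each $L\ge1$ there is a $\theta$-psh function $\varphi$, with $\sup\varphi=0$, such that in every chart
\[
\theta+dd^cM\varphi\ge cL^{-\nu}\omega\quad\text{on }\{(z,A)\in V_i'\times\cA:\ t<a(L-\rho_\cJ(z))\}.
\]
Here $\theta$ and $\omega$ are pulled back by $(z,A)\mapsto z$.
\end{prop}

\begin{proof}
Write $\rho=\rho_\cJ$ and $T=\theta_\varphi$. Take a point $(z,A)$ of this set and a nonzero tangent vector $(v,A')$. The value of $\theta+dd^cM\varphi$ on this vector is
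\[
\int T_{z+A\zeta}(v+A'\zeta)\chi(\zeta)\,d\zeta=\int_XT\wedge G,
\]
where $T_x(\cdot)$ is the Hermitian form of $T$. The $(n-1,n-1)$-form $G$ is smooth, semipositive, supported on the ellipsoid, and independent of $T$. Its mass $\int\omega\wedge G$ is comparable to $|v|^2+\|A'\|^2$. Normalize this mass to be $1$; then $\omega\wedge G\le Ce^{2nt}\omega^n$.

On the ellipsoid we have $e^\rho\le C(e^{\rho(z)}+e^{-t/2})$. Together with $t<a(L-\rho(z))$, this gives $t\le C(L-\rho)$ there. Thus, for constants $b,C$ independent of $L$,
\begin{equation}\label{test}
G\ge0,\qquad\int_X\omega\wedge G=1,\qquad\omega\wedge G\le Ce^{b(L-\rho)}\omega^n .
\end{equation}
The smooth forms satisfying \eqref{test} form a convex set. The positive currents in $\{\theta\}$ form a compact convex set. By the minimax theorem, it suffices to find for each such $G$ a current $T$ with $\int T\wedge G\ge cL^{-\nu}$.

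Put $\mu=\omega\wedge G$, and take $T=\theta_\varphi$ from Lemma \ref{distribute}, with $\sup\varphi=0$. Let $Y=\{\varphi>B(\rho-L)\}$. For a large constant $B$, \eqref{skoda} and \eqref{test} give
\[
\mu(X\setminus Y)\le C\int_Xe^{-c\varphi}e^{(b-cB)(L-\rho)}\omega^n\le Ce^{b-cB}\le\tfrac12 .
\]
Where $T_{ac}>0$, its least eigenvalue with respect to $\omega$ is at least $T_{ac}^n/(nT_{ac}^{n-1}\wedge\omega)$. Therefore, as densities,
\[
(T_{ac}\wedge G)\,(T_{ac}^{n-1}\wedge\omega)\ge\tfrac1nh(\{\theta\})\,\mu^2 .
\]
The Cauchy--Schwarz inequality on $Y$ yields
\[
\int_XT\wedge G\cdot\int_YT_{ac}^{n-1}\wedge\omega\ge\frac{h(\{\theta\})}{4n}.
\]
By Lemma \ref{tame}, applied to a large multiple of $\omega$, the second integral is at most $CL^\nu$.
\end{proof}

\section{Construction of a K\"ahler current: Proof of Theorem \ref{criterion}}\label{kahler}

We argue by induction on $n$. A proper irreducible subvariety of $X$ is the image of a smooth hypersurface in a tower over $X$. By Corollary \ref{inherit} and the induction hypothesis, it is in the Fujiki class. The same is true for subvarieties of any tower over $X$.

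Put $m=16n(n+1)$. After replacing $X$ by a tower, we have $P,\vartheta,w,D$ as in Proposition \ref{metric}. We also have a closed form $\theta$ with $h(\{\theta\})>0$. Fix a $\vartheta$-psh function $\phi$ with $\sup\phi=0$. Let $q=-\log|s|\ge0$, where $s$ is the canonical section of $\cO(D)$, and let $\Theta$ be the curvature of its metric.

The function $\ell(z,A)=\frac1n\log|\det A|_\omega=-t+O(1)$ is globally defined on the frame bundle. Moreover $\mathsf D\ell=1$, and $dd^c\ell$ is the pullback of a smooth closed form $\kappa$ on $X$. By \eqref{Pbound} and Lemma \ref{means}(ii),
\begin{equation}\label{ecc}
y+C\ \ge\ p-\ell\ \ge\ y+\bar w-C\ \ge\ y-\tfrac1m(q+nt)-C .
\end{equation}

Fix a smooth convex function $\tau$ with $\tau=0$ on $(-\infty,-1]$ and $\tau'=1$ on $[0,\infty)$. Off $D$, we have $dd^c\tau(\ell+q)\ge-C\omega$, and $\tau(\ell+q)$ vanishes unless $t\le q+C$. Apply Proposition \ref{positive} with $\cJ=\cO(-D)$ and $L=1$. It gives a $\theta$-psh function $\varphi_1$ and a constant $\Lambda>0$ such that
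\[
\Lambda M\varphi_1+\tau(\ell+q)\quad\text{is $\Lambda\theta$-psh on }(V_i'\setminus D)\times\cA\text{ for all }i .
\]
By Lemma \ref{means}(i), there is $\delta>0$ such that $\delta M\varphi\ge-t/8$ for every $\theta$-psh $\varphi$ with $\sup\varphi=0$. For such a $\varphi$, and for parameters $N,L\ge1$, define in each chart
\begin{align*}
F={}&\Lambda M\varphi_1+\tau(\ell+q)+M\phi+\tau(p+L-M\phi)\\
&+N(p-\ell)-\tfrac12\ell+\delta M\varphi .
\end{align*}
The sum of the third and fourth terms is $\vartheta$-psh, being a regularized maximum of $M\phi$ and $p+L$. It lies between $\max(M\phi,p+L)$ and $\max(M\phi,p+L)+1$. Hence
\begin{equation}\label{Fpos}
\Xi+dd^cF\ge\delta(\theta+dd^cM\varphi),
\end{equation}
where $\Xi=(\Lambda+\delta)\theta+(N+1)\vartheta+(N+\frac12)\kappa$ is a \emph{closed} form on $X$.

We now locate the minimum points of $F(z,\cdot)$ on $\cA$. All constants below are independent of $L$ and $\varphi$, and $L$ is large.

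\smallskip\noindent
\emph{Step 1: the ellipsoid is small.} The set $\cA$ is stable under shrinking $A$, so $\mathsf DF\le0$ at a minimum point. By \eqref{mono},
\[
\mathsf DF\ge\tau'(\ell+q)+\tau'(p+L-M\phi)-\tfrac12 .
\]
It follows that $\ell+q<0$ and $p+L<M\phi\le C$. Since $p\ge-t+\bar w-C\ge-Ct$, we get
\begin{equation}\label{lower}
t\ge q-C,\qquad t\ge L/C,
\end{equation}
with $C$ independent of $N$.

\smallskip\noindent
\emph{Step 2: the ellipsoid is not too eccentric.} Compare a minimum point $A$ with $A_0=e^{-t}\mathrm{Id}$, which has the same $t$ and $\ell$. By Lemma \ref{means}(i) and $L\le Ct$, the terms of $F$ other than $N(p-\ell)$ differ at $A$ and $A_0$ by at most $C_1t$. The constant $C_1$ does not depend on $N$. By \eqref{ecc} and \eqref{lower},
\[
0\ge F(z,A)-F(z,A_0)\ge N\Big(y-\frac{n+1}mt-C\Big)-C_1t .
\]
We now fix $N\ge\max(1,16nC_1)$. Then
\begin{equation}\label{round}
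y\le t/8n+C .
\end{equation}

\smallskip\noindent
\emph{Step 3: the ellipsoid is not too small.} Fix $m'\ge8n(\Lambda+N+1)$, and put
\[
\cJ'=\cO(-D)\,\cI(m'\varphi_1)\,\cI(m'\phi)\,\cI(m'w),\qquad q'=-\rho_{\cJ'} .
\]
Let $Z'\supset D$ be the zero set of $\cJ'$. By Lemma \ref{means}(ii) and \eqref{ecc},
\[
F\ge\tfrac t2-\tfrac t8-\tfrac t8-C(q'+1).
\]
So the minimum $u_i(z)=\min_{\cA}F(z,\cdot)$ is attained for $z\in V_i'\setminus Z'$. Evaluating at $A=e^{-q-L}\mathrm{Id}$ gives
\begin{equation}\label{upper}
u_i\le\tfrac12(q+L)+C .
\end{equation}
Since $q\le q'+C$, there is a constant $a\ge1$ such that every minimum point satisfies
\begin{equation}\label{notsmall}
t\le\tfrac a2\,(L+q'(z)).
\end{equation}

\smallskip\noindent
\emph{Step 4: strict positivity.} We now take for $\varphi$ the function given by Proposition \ref{positive} for $\cJ'$, $a$ and $L$. For large $L$, \eqref{lower} and \eqref{round} show that all minimum points are interior to $\cA$.

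Fix $z_0\in V_i'\setminus Z'$, and let $\cA'$ be the part of the interior of $\cA$ where $t<\frac{3a}4(L+q'(z_0))$. This set is connected and $U(n)$-invariant. It is pseudoconvex because $t$ is pluriharmonic and $\log\|A\|$ is psh. For $z$ near $z_0$, the set $\cA'$ contains the minimum points by \eqref{notsmall}. Moreover, $\{z\}\times\cA'$ lies in the set where Proposition \ref{positive} applies.

By \eqref{Fpos}, the sum of $F-cL^{-\nu}|z|^2$ and a local potential of $\Xi$ is psh there. Theorem \ref{loeb} gives
\[
\Xi+dd^cu_i\ge cL^{-\nu}\omega\quad\text{on }V_i'\setminus Z' .
\]

\smallskip\noindent
\emph{Step 5: gluing.} Let $z\in(V_i'\cap V_j')\setminus Z'$. By \eqref{lower} and \eqref{round}, a minimizing frame for chart $i$ also belongs to $\cA$ in chart $j$, once $L$ is large. The functions $\ell$ and $q$ are global. The dependence of $F$ on $M\varphi_1$, $M\phi$, $p$ and $M\varphi$ is Lipschitz, uniformly in $L$. So Lemma \ref{means}(iii) and \eqref{lower} give
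\[
|u_i-u_j|\le\varepsilon_L:=Ce^{-cL}.
\]
We use Richberg's gluing. Choose $\chi_i\in C_c^\infty(V_i')$ with $0\le\chi_i\le1$ and $\chi_i=1$ on $V_i$. Set
\[
u(z)=\max_{i:\,z\in V_i'}\big(u_i(z)+2\varepsilon_L\chi_i(z)\big).
\]
The $i$-th term does not contribute near $\partial V_i'$. Hence, on $X\setminus Z'$,
\[
\Xi+dd^cu\ge(cL^{-\nu}-Ce^{-cL})\,\omega .
\]
Fix $L$ so large that the coefficient is positive. By \eqref{upper}, $u-q/2$ is bounded above, so it extends across $Z'$ as a quasi-psh function. Then $\Xi+\frac12\Theta+dd^c(u-q/2)$ is a K\"ahler current on $X$. Thus $X$ is in the Fujiki class. \qed

\section{The Grauert--Riemenschneider criterion: Proofs of Theorems \ref{growth} and \ref{main}}\label{GR}

For smooth semipositive forms, the relation between $h$ and the volume was studied in \cite{KT}. For singular $T$ the difficulty is the behavior near $\{\phi=-\infty\}$.

\begin{proof}[Proof of Theorem \ref{growth}]
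We work on $X\times X$, and write $\omega_j=pr_j^*\omega$ and $\Phi=\phi\boxplus\phi$. Fix a smooth function $f$ with $0\le f\le B$, and a number $R\ge1$. Constants may depend on $f$ and $R$, but not on $\varepsilon\in(0,1/4)$. Put
\[
\eta=\theta\boxplus\theta+2\varepsilon(\omega_1+\omega_2),\qquad t=(B+R)/\varepsilon,\qquad\cM=\cM(t).
\]
Let $\psi$ be the largest nonpositive $(\theta+2\varepsilon\omega)$-psh function on $X$, and put $\Psi=\psi\boxplus\psi$. Let $u$ be the largest $\eta$-psh function below $f$. Applying the definition of $\psi$ in each variable in turn gives
\[
\Phi\le\Psi\le u\le\Psi+B .
\]
The function $v=(1+\varepsilon)\Phi+R$ satisfies $v\le\Psi+R$ and
\[
\eta_v\ge T\boxplus T+\varepsilon(\omega_1+\omega_2).
\]

Put $b=(\Psi+u+v)/3$, $\Gamma=\eta_b$ and $W=\{\Psi<b\}$. Then $b\le\Psi+B+R$, and $W\supset\{u<v\}$. On $W$ we have $v>\Psi-B\ge\Phi-B$, so $\Phi>-t$ there. The current $3\Gamma$ dominates each of $\eta_\Psi$, $\eta_u$, $\eta_v$ and $\varepsilon\omega_j$. Define
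\[
J(j,k)=\int_W\omega_1^j\wedge\omega_2^k\wedge\Gamma^{2n-j-k},
\]
which is $0$ if $j>n$ or $k>n$. Note that
\begin{equation}\label{absorb}
\varepsilon J(j,1)\le3J(j,0),\qquad\varepsilon J(1,k)\le3J(0,k).
\end{equation}

The same integral with $\eta_\Psi$ in place of $\Gamma$ is at most $C\mu_j\mu_k$, where
\[
\mu_j=\int_{\{\phi>-t\}}\omega^j\wedge(\theta+2\varepsilon\omega+dd^c\psi)^{n-j}.
\]
Lemma \ref{envelope} gives $\mu_0\le C$. Taking $\varphi=\max(\psi,-t)$ in the definition of $\cM$ gives $\mu_j\le\cM$ for $j\ge2$.

Apply Lemma \ref{compare} to $\Psi$, $b$ and $\sigma=\omega_1^j\wedge\omega_2^k$. In each term of the Leibniz expansion, one of two things happens. Either one factor is replaced by $dd^c\omega_i$, which is bounded by $C\omega_i^2$. Or two factors are replaced by $d\omega_i\wedge d^c\omega_{i'}$. The latter is bounded by $C\omega_i^3$ if $i=i'$. If $i\neq i'$, it is bounded by $C(\omega_1^2\wedge\omega_2+\omega_1\wedge\omega_2^2)$, by the Cauchy--Schwarz inequality against products of positive $(1,1)$-currents. Each differentiated factor $\eta_\Psi$ or $\Gamma$ contributes a factor $\varepsilon$.

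If $j,k\ge2$, the errors are bounded by terms $CJ(j',k')$ with $j'\ge j$, $k'\ge k$ and $j'+k'>j+k$. Downward induction gives $J(j,k)\le C\cM^2$.

If $j\ge2$ and $k=0$, a factor $\omega_2$ can only arise together with $\varepsilon$. The errors are then bounded by multiples of $J(j',0)$ and $\varepsilon J(j',1)$ with $j'>j$, and of $\varepsilon J(j',k')$ with $j',k'\ge2$. By \eqref{absorb}, downward induction and symmetry,
\[
J(j,0)+J(0,j)\le C(\cM+\varepsilon\cM^2)\qquad(j\ge2).
\]

Finally, apply Lemma \ref{compare} to $u$, $v$ and $\sigma=1$. The error is at most
\[
C\varepsilon\big(J(2,0)+J(0,2)\big)+C\varepsilon^2\sum_{j+k=3}J(j,k)\le C(\varepsilon\cM+\varepsilon^2\cM^2).
\]
Since $\{u<v\}\supset\{2\Phi+R>B\}$, Lemma \ref{envelope} yields
\[
\int_{\{2\Phi+R>B\}}(T\boxplus T)_{ac}^{2n}\le I(\eta_f)+C(\varepsilon\cM+\varepsilon^2\cM^2).
\]
By hypothesis, $\varepsilon\cM=(B+R)\cM(t)/t$ tends to $0$ along a sequence $\varepsilon\to0$. Pass to this limit, let $R\to\infty$, and take the infimum over $f$.
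\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to show that $X$ is in the Fujiki class. Indeed, let $\pi$ be a modification with K\"ahler source. Then $\vol(\pi^*\{T\})>0$, so $\pi^*\{T\}$ is big by \cite{Bou02}, and a K\"ahler current in it pushes forward to one in $\{T\}$. By Theorems \ref{criterion} and \ref{growth}, we only need a current of positive mass with $\cM(t)=o(t)$, on $X$ or on a modification.

(b) If $\phi$ is bounded, then so is $\cM$, by the Chern--Levine--Nirenberg inequality. If $T$ has analytic singularities, resolve them and remove the divisorial part. The remaining current has bounded potentials and the same absolutely continuous mass.

(a) Take $\omega$ Gauduchon. If $n\le3$, the integral defining $\cM$ does not depend on $\varphi$. So let $n=4$. Replace $T$ by its non-pluripolar part, which is closed (the argument of \cite[Theorem 1.8]{BEGZ} is local) and has the same absolutely continuous part. We may thus assume that $dd^c\phi$ has no mass on $\{\phi=-\infty\}$.

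Put $\phi_t=\max(\phi,-t)$, and let $\varphi$ be $\omega$-psh with $\phi_t\le\varphi\le0$. Since $\omega$ is Gauduchon,
\[
e(\varphi):=\int_Xd\varphi\wedge d^c\varphi\wedge\omega^3=\int_X(-\varphi)\,dd^c\varphi\wedge\omega^3 .
\]
Stokes' formula and $\|\varphi\|_{L^1}\le\|\phi\|_{L^1}$ give
\[
\int_X(2\omega+dd^c\varphi)^2\wedge\omega^2=4\int_X\omega^4+\int_X\varphi\,dd^c\varphi\wedge dd^c\omega^2\le C(1+e(\varphi)).
\]
One more integration by parts gives
\[
e(\varphi)\le\int_X(-\phi_t)\,\omega_\varphi\wedge\omega^3\le C+Ce(\varphi)^{1/2}\big(e(\phi_t)^{1/2}+\|\phi\|_{L^2}\big).
\]
Hence $\cM(t)\le C(1+e(\phi_t))$. The measures $\omega_{\phi_t}\wedge\omega^3$ and $\omega_\phi\wedge\omega^3$ have the same total mass, and they agree on $\{\phi>-t\}$. Therefore
\[
e(\phi_t)\le\int_X(-\phi_t)\,\omega_{\phi_t}\wedge\omega^3=\int_X\min(-\phi,t)\,\omega_\phi\wedge\omega^3=o(t),
\]
by dominated convergence.
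\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The first assertion is a case of Theorem \ref{main}(b). For the second we use a computation from \cite{TW12,Chi16}. Let $n=3$, let $\omega$ be Gauduchon, and let $\theta$ represent a nef class $\alpha$ with $\alpha^3>0$. By the theorem of Tosatti--Weinkove \cite{TW10}, there are Hermitian forms $\gamma_\varepsilon=\theta+\varepsilon\omega+dd^cu_\varepsilon$ and constants $c_\varepsilon>0$ with $\gamma_\varepsilon^3=c_\varepsilon\omega^3$. Then
\[
\alpha^3=\int_X(\gamma_\varepsilon-\varepsilon\omega)^3\le\int_X\gamma_\varepsilon^3+3\varepsilon^2\int_X\gamma_\varepsilon\wedge\omega^2=c_\varepsilon\int_X\omega^3+O(\varepsilon^2).
\]
So $c_\varepsilon\ge c>0$ for small $\varepsilon$. A weak limit $T\in\alpha$ satisfies $T_{ac}^3\ge c\,\omega^3$, by the closedness noted in the proof of Lemma \ref{distribute}. Apply Theorem \ref{main}(a).
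\end{proof}

\begin{rem}\label{open}
By Theorem \ref{criterion}, Conjecture \ref{conjB} in dimension $n$ would follow from the inequality $h(\beta)\ge\vol(\beta)$ on manifolds of dimension $2n$. Likewise, Conjecture \ref{conjDP} would follow from $h(\beta)\ge\beta^{2n}$ for nef $\beta$. We have not proved these inequalities in general.

A regularization theorem with mass estimates of the kind needed for the first is stated in \cite[Theorem 1.2]{Pop08}, and is applied there to line bundles. We do not use it, because we could not verify its one-variable input (Theorem 1.1 of the arXiv version), for instance for the subharmonic function $-(-\log|z|)^{9/10}$.
\end{rem}

\end{document}
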